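\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\muhom}{\mu\mathit{hom}}
\newcommand{\mush}{\mu\mathit{sh}}
\DeclareMathOperator{\Hom}{Hom}
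\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SSu}{SS}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Recovering manifolds from wrapped Fukaya categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the wrapped Fukaya category over $\Z$ of a stably polarized Weinstein domain detects the invariants of topological surgery theory. In dimension at least ten, two simply-connected closed exact Lagrangians that are isomorphic in this category are homeomorphic, provided that one of them is a retract of the domain; there is a version for all fundamental groups. We also prove an existence theorem: if the domain is a simply-connected Poincar\'e complex and has the category that its cotangent bundle would have, then it is homotopy equivalent to a closed manifold. As applications, we show that isomorphic Lagrangians have equal $\rho$-invariants and that some null-homologous Legendrian spheres have no augmentations over $\Z$ for topological reasons.
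\end{abstract}

\maketitle

\section{Introduction}

Weinstein domains are symplectic handlebodies, the basic example being the disk cotangent bundle of a closed manifold. The main invariant of a Weinstein domain $X^{2n}$ is its wrapped Fukaya category $\W(X)$. Lazarev \cite{Laz} proved that for $n\ge 3$, the number of Weinstein handles needed to build $X$ exceeds the number of smooth handles needed by at most two. He deduced that $K_0(\W(X))$ needs no more generators than $H^n(X;\Z)$, and he raised the question of which categories occur and how the answer depends on the topology of $X$. His restrictions are homological, as is the theorem of Smale on which they are modeled. In this paper, we relate $\W(X)$ to the next layer of manifold topology, which is surgery theory.

We begin with the topological background. Surgery theory decides whether a Poincar\'e complex of dimension $n \ge 5$ is homotopy equivalent to a closed topological manifold, and whether a homotopy equivalence of manifolds is homotopic to a homeomorphism. Ranicki \cite{Ran} showed that both questions are about making Poincar\'e duality \textit{local}. A Poincar\'e complex satisfies duality only globally, whereas a manifold satisfies it on every open set, and a manifold structure amounts to a chain-level passage from the first property to the second.

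On the symplectic side, such questions have mostly been studied for a closed exact Lagrangian $L\subset T^*Q$. Abouzaid and Kragh \cite{Ab2, Kr, AK} proved that $L$ is isomorphic to the zero-section in the Fukaya category and that $L \to Q$ is a simple homotopy equivalence. Finer constraints began with Abouzaid's work on exotic spheres \cite{Ab1}. The normal invariant of $L\to Q$ is now known to be $2$-torsion, by Abouzaid, \'Alvarez-Gavela, Courte and Kragh \cite{AACK} and by Porcelli and Smith \cite{PS}. On the other hand, a recent preprint \cite{OAI} gives an example where $L$ is not Hamiltonian isotopic to $Q$. Porcelli and Smith also study the bordism classes of isomorphic Lagrangians in other symplectic manifolds. These finer constraints use generating functions or high-dimensional moduli spaces, and so draw on more than ordinary Floer chains. We will show that an isomorphism in the ordinary category over $\Z$ already controls the topological surgery invariants, in a domain that need not resemble a cotangent bundle.

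Throughout, a Weinstein domain $X$ is \textit{polarized} if it comes with a stable isomorphism $TX\cong \xi\otimes\C$ for an oriented real vector bundle $\xi$. Examples are cotangent bundles of oriented manifolds, their tree plumbings, and all domains with stably trivial complex tangent bundle. The category $\W(X)$ is $\Z$-graded and $\Z$-linear, with the grading and orientation data given by $\xi$. A \textit{closed brane} is a closed connected exact Lagrangian with the grading and relative spin structure that make it an object of $\W(X)$.

\subsection{Isomorphic Lagrangians}
Our first result recovers a Lagrangian from its isomorphism class.

\begin{theorem}\label{thm: unique}
Let $X^{2n}$, $n\ge 5$, be a polarized Weinstein domain and let $L_0, L_1$ be closed branes that are isomorphic in $\W(X)$. Suppose that there is a retraction $r: X\to L_0$ such that $r|_{L_1}$ is injective on $\pi_1$. Then $r|_{L_1}$ is a homotopy equivalence, and it is induced by a topological h-cobordism from $L_1$ to $L_0$. If $Wh(\pi_1(L_0))=0$, then $r|_{L_1}$ is homotopic to a homeomorphism.
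\end{theorem}

The retraction is only required to be continuous. When $L_0$ and $L_1$ are simply-connected, the two conditions involving $\pi_1$ are automatic.

\begin{examples}
Let $X$ be a tree plumbing of $T^*Q_1,\dots,T^*Q_k$, where the $Q_i$ are simply-connected of dimension $n\ge5$. Each $Q_i$ is a retract of $X$. So a simply-connected closed brane isomorphic to $Q_i$ is homeomorphic to $Q_i$. This stays true after attaching any smoothly trivial Weinstein cobordism to $X$.
\end{examples}

\begin{examples}
The simplest case is $X=T^*Q$ with $Q$ oriented. There every closed exact Lagrangian satisfies the hypotheses by \cite{Ab2, Kr}, and so is h-cobordant to $Q$. Exotic Weinstein structures on the same manifold can contain many more Lagrangians: by \cite{LazMax}, any finite collection of manifolds with almost symplectomorphic disk cotangent bundles can be realized as Lagrangian deformation retracts of one Weinstein domain. Theorem \ref{thm: unique} says that those which are not h-cobordant must be different objects of its Fukaya category.
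\end{examples}

\subsection{Cotangent bundles of Poincar\'e complexes}
Our second result produces a manifold when no Lagrangian is given. Suppose that $X^{2n}$ has the homotopy type of a simply-connected $n$-dimensional Poincar\'e complex. A module $E$ over $\W(X)$ is \textit{proper} if it takes every object to a perfect complex of abelian groups. If $X$ were a cotangent bundle, the zero-section would give a proper module of rank one with self-Ext groups $H^*(X;\Z)$.

\begin{theorem}\label{thm: exist}
Let $X^{2n}$, $n\ge5$, be a polarized Weinstein domain with the homotopy type of a simply-connected $n$-dimensional Poincar\'e complex. Suppose that $\W(X)$ has a proper module $E$ such that $\chi(E(T))=1$ for some twisted complex $T$ and $\Ext^*(E,E)\cong H^*(X;\Z)$ as abelian groups. Then $X$ is homotopy equivalent to a closed topological $n$-manifold.
\end{theorem}

By \cite{Laz}, such a domain has a presentation with a single $n$-handle. So the hypothesis concerns a module over one algebra, the wrapped Floer algebra of the co-core. For a cotangent bundle of a spin manifold this algebra is the chains on the based loop space, and we obtain a converse.

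\begin{corollary}\label{cor: loops}
Let $X^{2n}$, $n\ge 5$, be a polarized Weinstein domain homotopy equivalent to a simply-connected Poincar\'e complex $P^n$. If $Tw\,\W(X)$ is quasi-equivalent to $Tw\, C_{-*}(\Omega P;\Z)$, then $P$ is homotopy equivalent to a closed topological manifold.
\end{corollary}
\begin{proof}
The trivial module $\Z$ is proper, has Euler characteristic one on the generator, and has self-Ext groups $H^*(P;\Z)$.
\end{proof}

\begin{examples}
There are simply-connected $5$-dimensional Poincar\'e complexes that are not homotopy equivalent to manifolds, detected by the exotic class of Gitler and Stasheff \cite{GS}. A framed $10$-dimensional thickening of such a complex $P$ admits Weinstein structures \cite{CE}. By Corollary \ref{cor: loops}, none of them has the wrapped Fukaya category that $T^*P$ would have.
\end{examples}

\subsection{Algebraic h-cobordisms}
Theorem \ref{thm: unique} is a consequence of a result that needs no assumption on the dimension or on the topology of $X$. A \textit{Poincar\'e sheaf} is a constructible complex of sheaves with a non-degenerate symmetric form. A closed oriented manifold mapping to $X$ gives one by pushing forward its constant sheaf. Two such manifolds are \textit{algebraically h-cobordant over $X$} if their sheaves are cobordant through Poincar\'e sheaves without any change in cohomology with local coefficients; see Definition \ref{def: hcob}.

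\begin{theorem}\label{thm: hcob}
Let $X$ be a polarized Weinstein domain. Closed branes that are isomorphic in $\W(X)$ are, for suitable orientations, algebraically h-cobordant over $X$.
\end{theorem}

Let $\LL$ be the symmetric L-theory spectrum of $\Z$. A closed oriented manifold has a fundamental class in $\LL$-homology. After inverting $2$, this is Sullivan's class in $KO$-homology.

\begin{corollary}\label{cor: rho}
Let $L_0,L_1$ be isomorphic closed branes in a polarized Weinstein domain $X^{2n}$, oriented as in Theorem \ref{thm: hcob}. Then their fundamental classes agree in $H_n(X;\LL)$. If $n$ is odd, they have the same $\rho$-invariant for every homomorphism from $\pi_1(X)$ to a finite group $G$.
\end{corollary}

For instance, suppose that $L_0$ and $L_1$ are lens spaces whose fundamental groups map isomorphically to a group $G$ of odd order. Then they are isometric, since $\rho$ classifies such lens spaces \cite{AB}. This includes the case $n=3$.

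Here is the idea of the proofs. By Ganatra, Pardon and Shende \cite{GPS3}, a module $E$ is a microlocal sheaf on the core of $X$. So $\Ext^*(E,E)$ is the cohomology of a sheaf $\muhom(E,E)$ on the core. We show that this sheaf carries a homotopy-coherent symmetric form, which at a generic point is the trace form on a matrix algebra. Hence every proper module satisfies local Poincar\'e duality in Ranicki's sense, however singular the core is. This leads to Theorem \ref{thm: exist}. A closed brane $L$ need not lie in the core, so to compare it with its module we construct a microlocal sheaf in $X\times\C$ with one end on $L$ and one on the core. The stop removal theorem shows that the resulting cobordism is an h-cobordism. Finally, surgery theory needs quadratic forms rather than symmetric ones, but by an observation of Weiss \cite{We} the two agree on the complexes that occur here.

The duality of $\muhom$ and the microlocal trace are due to Kashiwara and Schapira \cite{KS}. Related Calabi--Yau structures were constructed by Shende and Takeda \cite{ST} and by Kuo and Li \cite{KL}. The use of self-dual sheaves to define characteristic classes goes back to Cappell and Shaneson \cite{CS}. Comparing a Lagrangian with the core inside $X\times \C$ is an idea from the work of Sylvan \cite{Syl} and of Nadler and Shende \cite{NS}.

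Our argument does not detect smooth structures, and it uses the polarization in order to apply \cite{GPS3}.

\begin{question}
Do Theorems \ref{thm: unique} and \ref{thm: exist} hold for all Liouville domains with $c_1=0$? In Theorem \ref{thm: exist}, can the manifold always be chosen smooth?
\end{question}

\subsection{Results for Legendrian spheres}
Let $\Lambda$ be a Legendrian sphere in the boundary of a subcritical domain $X$, and let $\mathcal A(\Lambda)$ be the endomorphism algebra of its linking disk in the category of $X$ stopped at $\Lambda$. As in \cite{Laz}, we use this algebra in place of the Chekanov--Eliashberg DGA with loop space coefficients. Lazarev showed that a homologically primitive sphere in $(S^{n-1}\times S^n,\xi_{std})$ has no finite-dimensional representations. For representations over $\Z$, the obstruction lifts from homology to $\LL$-homology.

\begin{corollary}\label{cor: leg}
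Let $X^{2n}$, $n\ge3$, be a polarized subcritical domain and let $\Lambda\subset\partial X$ be a Legendrian sphere. If $\mathcal A(\Lambda)$ has a module with underlying complex $\Z^d$, then $d\,[\Lambda]=0$ in $H_{n-1}(X;\LL)$.
\end{corollary}

\begin{examples}
For large $k$, let $M=S^k\cup_3 e^{k+1}$. Let $X^{2n}$ be a framed subcritical thickening of $M$ with $n=k+5$. Adams \cite{Ad} constructed a map $\Sigma^4M\to M$ that is an isomorphism in K-theory. Its restriction to the bottom cell is a class in $\pi_{n-1}(X)$, which by the h-principle for Legendrian immersions is represented by Legendrian spheres in $\partial X$. Any such sphere $\Lambda$ is null-homologous, but it has order three in $KO[\frac12]$-homology. Since $\LL[\frac12]\simeq KO[\frac12]$, the rank of every representation of $\mathcal A(\Lambda)$ over $\Z$ is divisible by three. In particular, $\Lambda$ has no augmentation over $\Z$.
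\end{examples}

The rest of the paper is organized as follows. Section \ref{sec: background} states the results we use from surgery theory, sheaf theory and Floer theory. Section \ref{sec: proofs} contains the proofs.

\section{Background}\label{sec: background}

Sheaves take values in the derived $\infty$-category of $\Z$ and all functors are derived; see \cite{Vol} for the six operations in this setting. \textit{Constructible} means $\R$-constructible with perfect stalks. We write $\omega_P$ for the dualizing complex of a space $P$, $D$ for Verdier duality, and $C_2$ for the group of order two.

\subsection{Poincar\'e sheaves and surgery}

\subsubsection{Definitions}\label{sssec: defs}
Let $P$ be a locally compact polyhedron or subanalytic set. An \textit{$n$-dimensional form} on a constructible sheaf $A$ is a morphism $(A\otimes A)_{hC_2}\to\omega_P[-n]$. We call $A$ a \textit{Poincar\'e sheaf} if the adjoint map $A\to DA[-n]$ is an isomorphism. A \textit{cobordism} between Poincar\'e sheaves $A_0,A_1$ consists of a constructible sheaf $B$, maps $B\to A_i$, and a homotopy between the two pulled-back forms, such that the resulting sequence
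\[
B\to A_0\oplus A_1\to DB[-n]
\]
is a fiber sequence. Cobordisms can be composed. Poincar\'e sheaves and cobordisms push forward along proper simplicial maps.

If $P$ is compact of dimension at most $n$, the space of $n$-dimensional forms on $\Z_P$ is the discrete set $H_n(P;\Z)$. In particular, for a closed $n$-manifold $L$, the Poincar\'e forms on $\Z_L$ are exactly the orientations of $L$.

Cobordisms arise geometrically as follows. Let $P$ be compact with a collared subspace $\partial P$, and let $P^\circ$ be $P$ with an open exterior collar attached. Suppose that $A$ is an $(n+1)$-dimensional Poincar\'e sheaf on $P^\circ$ that is pulled back from $\partial P$ on the two-sided collar. Pullback along an interval is fully faithful, so $A|_{\partial P}$ is an $n$-dimensional Poincar\'e sheaf. The map $A|_P\to A|_{\partial P}$ is then a null-cobordism on $P$. Indeed, the fiber sequence $\omega_{\partial P}\to\omega_P\to\omega_{P^\circ}|_P$ provides the homotopy, and exactness is Poincar\'e--Lefschetz duality.

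Now let $P$ be compact and connected. A constructible sheaf $A$ is \textit{globally acyclic} if $\Gamma(P;A\otimes\cL)=0$ for the local system $\cL=\Z[\pi_1P]$, or equivalently for all local systems. This property is preserved by $D$ and by pushforward.

\begin{definition}\label{def: hcob}
A cobordism is an \textit{h-cobordism} if both maps $B\to A_i$ have globally acyclic fibers. Closed oriented manifolds $L_0,L_1$ with maps to $X$ are \textit{algebraically h-cobordant over $X$} if these maps are represented by simplicial maps $f_i:L_i\to P$ to a finite complex $P\simeq X$ such that $f_{0*}\Z$ and $f_{1*}\Z$ are h-cobordant.
\end{definition}

The two fibers are dual up to a shift, so it suffices to check one of them.

\subsubsection{Algebraic surgery}
Let $P$ be a finite simplicial complex. Ranicki works with finite chain complexes $C$ of $(\Z,P)$-modules. Such a complex determines a sheaf $A$ whose stalk on the open simplex $\sigma$ is dual to $\bigoplus_{\tau\ge\sigma}C(\tau)$. This is an anti-equivalence onto the sheaves constructible for the triangulation, and it identifies $C\otimes_{(\Z,P)}C$ equivariantly with $\Gamma(P;A\otimes A)^\vee=\Hom(A\otimes A,\omega_P)$; see \cite[\S\S4--9]{Ran} and \cite[\S4]{Wo}. Thus Poincar\'e sheaves are Ranicki's locally Poincar\'e symmetric complexes, and globally acyclic sheaves are his globally contractible complexes. Using homotopy orbits of $\Hom(A\otimes A,\omega_P[-n])$ in place of homotopy fixed points gives the \textit{quadratic} versions of all these notions. We need three facts.

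\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} \cite[\S\S14--15]{Ran} The cobordism group of $n$-dimensional Poincar\'e sheaves is $H_n(P;\LL)$, where $\LL$ is $4$-periodic and $\pi_0\LL=\Z$ by the signature. If $\dim P\le n$, this group equals $H_n(P;\LL\langle0\rangle)$. It then has a \textit{degree} map to $H_n(P;\Z)$, which records the signatures of the stalks on the $n$-simplices.

\item\label{R2} \cite[\S18, \S25]{Ran} Let $Q^n$, $n\ge5$, be a closed oriented triangulated manifold. Let $\mathcal S(Q)$ be the set of homotopy equivalences from closed topological manifolds to $Q$, up to h-cobordism. Then $\mathcal S(Q)$ injects into the cobordism group of $n$-dimensional quadratic Poincar\'e sheaves on $Q$, where sheaves and cobordisms are required to be globally acyclic. A simplicial homotopy equivalence $f:L\to Q$ goes to a quadratic refinement of the orthogonal complement of $\Z_Q$ in $f_*\Z_L$.

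\item\label{R3} \cite[\S\S9, 14--17]{Ran}, \cite[\S1]{KMM} Let $\LL^q$ be the quadratic L-spectrum of $\Z$. Let $\mathbb N$ and $\overline{\mathbb N}$ be the cofibers of $\LL^q\langle1\rangle\to\LL\langle0\rangle$ and $\LL^q\to\LL$. The map $\mathbb N\to\overline{\mathbb N}$ is $\Z\to\Z/8$ on $\pi_0$ and an isomorphism on higher homotopy groups. A simply-connected Poincar\'e complex $P^n$, $n\ge5$, has a normal signature $\nu(P)\in H_n(P;\mathbb N)$ of degree $[P]$. If $\nu(P)$ lifts to $H_n(P;\LL\langle0\rangle)$, then $P$ is homotopy equivalent to a closed topological manifold.

Let $VL^n(P)$ be the cobordism group obtained by asking the duality conditions to hold only modulo globally acyclic sheaves. The map $H_n(P;\LL)\to H_n(P;\overline{\mathbb N})$ factors through $VL^n(P)$, and the class of $(\Z_P,[P])$ in $VL^n(P)$ goes to the image of $\nu(P)$.
\end{enumerate}

In \ref{R2}, Ranicki's theorem identifies $\mathcal S(Q)$ with a connective version of the cobordism group. That version injects into the one above because $H_{n+1}(Q;\LL^q/\LL^q\langle1\rangle)=0$.

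\subsection{Microlocal sheaves}
The reference for this subsection is \cite{KS}. Let $M$ be a real analytic manifold and let $\pi:T^*M\to M$ be the projection. Specialization along the diagonal, $\nu=i^*j_*p^*$, takes sheaves on $M\times M$ to conic sheaves on $TM$; here $p,j,i$ are the maps in the deformation to the normal cone. The Fourier--Sato transform $A\mapsto A^\wedge$ is an equivalence from conic sheaves on $TM$ to conic sheaves on $T^*M$. If $U\subset T^*M$ is an open set whose fibers are convex cones, with polar $U^\circ$, then naturally in $U$,
\begin{equation}\label{eqn: fourier}
\Gamma(U;A^\wedge)=\Gamma_{U^\circ}(TM|_{\pi(U)};A).
\end{equation}
Writing $a$ for the antipodal map, there is also an isomorphism
\begin{equation}\label{eqn: fourierdual}
(a^*DA)^\wedge\cong\mathcal Hom(A^\wedge,\pi^*\omega_M);
\end{equation}
see \cite[Proposition 3.7.12]{KS} for both. Put $\mu(K)=(\nu K)^\wedge$. The sheaf $\mu(G\boxtimes DF)$ is supported in the intersection $\SSu(F)\cap \SSu(G)$ of the singular supports. For constructible $F$ and $G$, it is the constructible sheaf $\muhom(F,G)$. This is the Hom sheaf in the sheaf of categories $\mush$ of microlocal sheaves. We use two further facts about constructible $F$ and $G$.

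\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} The set $\SSu(F)$ is Lagrangian of pure dimension. Near a generic point it is the conormal bundle of a submanifold $S$. There $F$ is microlocally isomorphic to $V\otimes\Z_S$ for a complex $V$, the \textit{microstalk} \cite[Theorem 6.5.4, Proposition 6.6.1]{KS}.
\item\label{M2} Suppose that a function $h$ on an open subset of $S^*M$ vanishes on $\SSu(F)$ and $\SSu(G)$. Then $\muhom(F,G)$ is locally constant along the contact vector field of $h$. This follows from the normal cone estimate for the singular support of $\muhom(F,G)$ \cite[Corollary 6.4.3, Proposition 5.4.5]{KS}.
\end{enumerate}

\subsection{Wrapped Fukaya categories}
Let $Y$ be a Weinstein manifold and let $\ff$ be a mostly Legendrian closed subset of its contact boundary, called a \textit{stop}. The category $\W(Y,\ff)$ is generated by the co-cores of $Y$ and the linking disks of $\ff$. This and the following facts are proved in \cite{GPS2}.

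\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} Suppose that $T_t$, $t\ge0$, is a positive isotopy whose boundary leaves every compact subset of the complement of $\ff$. Then $H^*\Hom(T_0,T')=\varinjlim HF^*(T_t,T')$.
\item\label{W2} For $\ff'\subset\ff$, the category $\W(Y,\ff')$ is the quotient of $\W(Y,\ff)$ by the linking disks of $\ff\setminus\ff'$.
\item\label{W3} Let $K$ be the core of $X$ and let $\fg\subset S^1$ be finite. There is a fully faithful K\"unneth functor $\W(X)\otimes\W(\C,\fg)\to\W(X\times\C,K\times\fg)$. It takes $L\otimes\gamma$ to a cylindrical perturbation of $L\times\gamma$, and products of co-cores with linking arcs to linking disks.
\item\label{W4} Stopping at the core of a Liouville hypersurface gives the same category as deleting a standard neighborhood of the hypersurface.
\end{enumerate}

The \textit{relative core} of $(Y,\ff)$ is the union of the core of $Y$ and the Liouville cone over $\ff$. We truncate it at a contact level and write $\fc$ for the resulting compact set, so that $\partial\fc=\ff$. As above, $\fc^\circ$ is $\fc$ with an open collar attached.

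After a perturbation, we may assume that all data are real analytic and that the Liouville field is linear with rational eigenvalues near its zeros. Then $\fc$ is subanalytic \cite[\S7]{GPS3}. This assumption passes from $X$ to $X\times\C$. Modules are covariant, so an object $T$ defines the module $\Hom(T,-)$.

\begin{theorem}[{\cite[Theorem 1.4 and \S7]{GPS3}, \cite{NS}}]\label{thm: gps}
Let $Y$ be polarized. For some $k$, the product of a large subdomain of $Y$ with a $2k$-ball embeds as a Liouville hypersurface in a cosphere bundle $S^*M$, compatibly with polarizations, so that the following holds for the Legendrian $\Sigma=\fc^\circ\times(-1,1)^k$.
\begin{enumerate}
\item Modules over $\W(Y,\ff)$ are equivalent to microlocal sheaves supported on $\Sigma$. Up to a shift, the microstalk at a generic point is the value of the module on the corresponding co-core or linking disk.
\item Microlocalization along $\Sigma$ has an exact right inverse, the doubling functor. It takes objects with perfect microstalks to constructible sheaves on $M$.
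\end{enumerate}
\end{theorem}

We will not need any naturality of this equivalence in $(Y,\ff)$.

\section{Proofs of Main Results}\label{sec: proofs}

We start by constructing the symmetric form, first for a single sheaf $F$ on a real analytic manifold $M$. Write $\PP(F)=\mu(F\boxtimes DF)$.

\begin{proposition}\label{prop: form}
For every bounded complex of sheaves $F$ on $M$, there is a morphism $q_F:(\PP(F)\otimes\PP(F))_{hC_2}\to\pi^*\omega_M$ with the following properties.
\begin{enumerate}
\item If $F$ is constructible, the adjoint $\PP(F)\to\mathcal Hom(\PP(F),\pi^*\omega_M)$ is an isomorphism.
\item A morphism $F\to G$ identifies $(\PP(F),q_F)$ with $(\PP(G),q_G)$ away from the singular support of its cone.
\item Let $F$ be constructible, with microstalk $V$ at a generic point of $\SSu(F)$. Near that point, $\PP(F)$ is the constant sheaf $\End(V)$ on $\SSu(F)$. The pairing is $(x,y)\mapsto\tr(xy)$ times a local orientation, where $\tr$ is the supertrace.
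\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $C_2$ acts on a space $Z$ by an involution $s$. For a sheaf $B$ on $Z$, put $NB=B\otimes s^*B$. This is the pullback of $B\boxtimes B$ along the equivariant map $(\mathrm{id},s):Z\to Z\times Z$, and so it is an equivariant sheaf. The functor $N$ is symmetric monoidal. Since $C_2$ is abelian, there is an equivariant isomorphism $N(s^*B)\cong NB$.

We will define a form on $\mu(F\boxtimes F')$ for any pairing $e:F\otimes F'\to\omega_M$, naturally in the triple $(F,F',e)$. Let $s$ exchange the factors of $M\times M$, let $p_1$ be the first projection, and put $K=F\boxtimes F'=p_1^*F\otimes s^*p_1^*F'$. Then $e$ gives an equivariant map
\begin{equation}\label{eqn: crossed}
NK\cong N(p_1^*(F\otimes F'))\to N(p_1^*\omega_M)=\omega_{M\times M}.
\end{equation}
The involution $s$ extends to the deformation to the normal cone and acts on $TM$ as $a$. The functor $\nu$ is lax symmetric monoidal and commutes with these actions. So \eqref{eqn: crossed} induces an equivariant map
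\begin{equation}\label{eqn: special}
N(\nu K)\to\nu(\omega_{M\times M})=\omega_{TM}.
\end{equation}

Let $U$ be as in \eqref{eqn: fourier}. Its non-empty fibers are open, so $U^\circ\cap a(U^\circ)$ is the zero-section over $\pi(U)$. Taking the external product and pulling back along $(\mathrm{id},a)$, we get equivariant maps of sections over $TM|_{\pi(U)}$:
\[
\Gamma_{U^\circ}(\nu K)\otimes\Gamma_{U^\circ}(\nu K)\to\Gamma_{\pi(U)}(N(\nu K))\to\Gamma_{\pi(U)}(\omega_{TM})=\Gamma(\pi(U);\omega_M).
\]
The action on the last term is trivial, since $a$ fixes the zero-section. These maps are natural in $U$, and the sets $U$ form a basis for the conic topology. By \eqref{eqn: fourier}, they sheafify to a form on $\mu(K)$ with values in $\pi^*\omega_M$. We define $q_F$ by taking $F'=DF$ and letting $e$ be evaluation.

To prove (2), pair $F$ with $DG$ using the given morphism. The maps of pairs $(F,DF)\leftarrow(F,DG)\to(G,DG)$ respect the pairings. Hence the maps
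\[
\PP(F)\leftarrow\mu(F\boxtimes DG)\to\PP(G)
\]
respect the forms. Their cones are supported in the singular support of the cone of $F\to G$.

Next we prove (1). If $F$ is constructible, then $s^*K=DF\boxtimes F=DK$, so \eqref{eqn: crossed} is a perfect pairing. The pairing \eqref{eqn: special} is the boundary pairing for the Verdier duality between $j_!p^*K$ and $j_*p^*DK$. So it is perfect too, and it identifies $\nu K$ with $a^*D\nu K$; compare \cite[Proposition 8.4.13]{KS}.

The last step of our construction applies to any conic sheaf $A$ and its dual. It gives a natural map
\[
\theta_A:\Phi(A):=(a^*DA)^\wedge\to\Psi(A):=\mathcal Hom(A^\wedge,\pi^*\omega_M),
\]
and we must show that $\theta_A$ is an isomorphism. This is local on $M$, so we may take $M=\R^m$. Both $\Phi$ and $\Psi$ take colimits to limits. Conic sheaves are generated under colimits and shifts by the sheaves $A=\Z_{B\times\gamma}$, where $B$ is a compact convex polytope and $\gamma$ is a closed convex polyhedral cone. So it suffices to treat these.

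For $A_0=\Z_{B\times0}$, our pairing is the pullback by $\pi$ of the Verdier pairing between $\Z_B$ and $D\Z_B$. Hence $\theta_{A_0}$ is an isomorphism. In general, the restriction map $\rho:A\to A_0$ generates $\Hom(A,A_0)=\Z$. The functors $\Phi,\Psi$ are fully faithful on constructible sheaves, so $\Psi(\rho)\theta_{A_0}$ generates $\Hom(\Phi(A_0),\Psi(A))=\Z$. By \eqref{eqn: fourierdual}, $\Phi(A)$ and $\Psi(A)$ are isomorphic, and their endomorphism ring is $\Z$. Thus $\theta_A$ is an integer multiple of an isomorphism. The identity $\theta_A\Phi(\rho)=\Psi(\rho)\theta_{A_0}$ forces this integer to be $\pm1$.

Finally, for (3) we may assume that $F=V\otimes\Z_S$, by (2) and \ref{M1}. The pairing is then a tensor product of two pairings. One is the crossed evaluation on $V\otimes V^\vee$, which is $\tr(xy)$. The other is the pairing on the rank one sheaf $\PP(\Z_S)$, which is perfect by (1) and is therefore a local orientation.
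\end{proof}

We now transfer this to Fukaya categories. Let $(Y^{2d},\ff)$ be as in Theorem \ref{thm: gps}. We identify modules with microlocal sheaves, so that a module has a support in $\fc$. Let $\cL$ be a local system of free abelian groups on $Y$. We write $E\otimes\cL$ for the microlocal sheaf obtained by gluing direct sums of copies of $E$ using the transition functions of $\cL$. Its support lies in that of $E$.

\begin{proposition}\label{prop: modules}
To proper modules $E,E'$ over $\W(Y,\ff)$ one can associate a constructible sheaf $\HH(E,E')$ on $\fc$, exact in each variable and supported in the intersection of their supports, with the following properties.
\begin{enumerate}
\item $\Gamma(\fc;\HH(E,E')\otimes\cL)=\Hom(E,E'\otimes\cL)$.
\item The restriction of $\PP(E):=\HH(E,E)$ to $\ff$ is a $(d-1)$-dimensional Poincar\'e sheaf, and $\PP(E)$ is a null-cobordism of it. If $\ff=\emptyset$, then $\PP(E)$ is a $d$-dimensional Poincar\'e sheaf.
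\item Suppose that the cone of $E\to E'$ vanishes along a component of $\ff$. Then $\PP(E)$ and $\PP(E')$ restrict to isomorphic Poincar\'e sheaves on that component.
\item At a generic point with microstalk $V$, the stalk of $\PP(E)$ is $\End(V)$, with pairing $\pm\tr(xy)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F,F'$ be the doubles of $E,E'$, and restrict $\muhom(F,F')$ to $\Sigma=\fc^\circ\times(-1,1)^k$. The momenta dual to the last $k$ coordinates vanish on $\Sigma$. So by \ref{M2}, this sheaf is pulled back from a sheaf $\HH(E,E')$ on $\fc^\circ$. The Reeb coordinate near the Liouville hypersurface also vanishes on $\Sigma$, and its contact vector field restricts to the Liouville field. So on the collar, $\HH(E,E')$ is pulled back from $\ff$. The functor $\muhom(F,-)$ commutes with direct sums of copies of a constructible sheaf, and (1) follows.

Let $m=\dim M$, so that $m-1=d+k$. Since the polarization is oriented, near $\Sigma$ we have $\pi^*\omega_M=\Z[m]=\omega_{S^*M}[1-m]$. The source of $q_F$ is supported on $\Sigma$ there, so $q_F$ factors uniquely through $\omega_\Sigma[-d-k]$. This sheaf is the pullback of $\omega_{\fc^\circ}[-d]$. Pullback along a cube is fully faithful, so $q_F$ descends to a $d$-dimensional form on $\fc^\circ$. It is Poincar\'e by Proposition \ref{prop: form}(1), and Section \ref{sssec: defs} gives (2). Parts (3) and (4) are the remaining parts of Proposition \ref{prop: form}.
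\end{proof}

The result for Legendrian spheres follows at once.

\begin{proof}[Proof of Corollary \ref{cor: leg}]
Since $X$ is subcritical, the linking disk generates $\W(X,\Lambda)$. So the given module defines a proper module $E$ with microstalk $\Z^d$ along $\Lambda$, up to a shift. Then $\PP(E)|_\Lambda$ is a local system in degree zero, and it is constant because $\Lambda$ is simply-connected. A form on such a sheaf is determined by its pairing. Hence $\PP(E)|_\Lambda$ is the product of the manifold $\Lambda$ with the trace form on $d\times d$ matrices. That form is positive on symmetric matrices and negative on skew-symmetric ones, so it has signature $d$. By Proposition \ref{prop: modules}(2) and \ref{R1}, $d\,[\Lambda]=0$ in $H_{n-1}(X;\LL)$.
\end{proof}

Next we construct the h-cobordism between isomorphic branes.

\begin{proof}[Proof of Theorem \ref{thm: hcob}]
Let $L_0\cong L_1$ be the branes, let $K$ be the core of $X$, and let $Y=\widehat X\times\C$. The contact boundary of $Y$ contains $X\times S^1$ with contact form $\lambda+d\theta$, and positive wrapping increases $\theta$. Let $Z^t$ be the Liouville flow of $X$. Near any angle $c$, the contact flow
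\begin{equation}\label{eqn: contract}
(x,c+\theta)\mapsto(Z^{-t}(x),c+e^{-t}\theta)
\end{equation}
contracts onto $K\times\{c\}$. It is positive where $\theta<0$.

Fix angles $0<\theta_0<\theta_1<\pi$ and put $\fg=\{0,\theta_0,\theta_1,\pi\}$. Since $L_i$ is exact, it has a Legendrian lift to $X\times\R$. Using \eqref{eqn: contract}, we shrink this lift to a Legendrian $\Lambda_i$ close to $K\times\{\theta_i\}$. Define
\[
K_+=K\times\{0\},\qquad K_-=K\times\{\pi\},\qquad\ff=K_+\sqcup\Lambda_0\sqcup\Lambda_1\sqcup K_-.
\]
The relative core of $(Y,\ff)$ is the union of $K\times\R$ and the cones over $\Lambda_0$ and $\Lambda_1$. The stop $\ff$ lies in a standard neighborhood of the hypersurface $X\times\fg$. So \ref{W3} and \ref{W4} give a functor
\[
\W(X)\otimes\W(\C,\fg)\to\W(Y,\ff).
\]

Choose points of $S^1$ slightly before $0$, $\theta_i$ and $\pi$, outside that neighborhood. Let $\alpha_i$ be an arc joining the first point to the second, $\beta_i$ an arc joining the second to the third, and $\gamma$ an arc joining the first to the third. With suitable gradings, there is an exact triangle $\beta_i\to\gamma\to\alpha_i$ in $\W(\C,\fg)$. Let $A_i$, $I_i$, $B_i$ be the modules defined by $L_i\otimes\alpha_i$, $L_i\otimes\gamma$, $L_i\otimes\beta_i$. Since $L_0\cong L_1$, we have $I_0\cong I_1$, and we call this module $I$. Thus for $i=0,1$ there is an exact triangle
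\begin{equation}\label{eqn: triangle}
A_i\to I\to B_i.
\end{equation}

We first find the supports of these modules. The boundary of each of the three Lagrangians consists of two Legendrian lifts of $L_i$. A lift lying before $0$ or $\pi$ wraps into $K_+$ or $K_-$ by \eqref{eqn: contract}. After an isotopy in the complement of $\ff$, a lift lying before $\theta_i$ is a Reeb translate of $\Lambda_i$, and it wraps into $\Lambda_i$ by the Reeb flow. By \ref{W1}, these isotopies compute the modules. Each of them stays away from the linking disks of the other components of $\ff$. Therefore, by \ref{M1},
\begin{itemize}
\item the support of $I$ meets $\ff$ only in $K_+\sqcup K_-$;
\item the support of $A_i$ meets $\ff$ only in $K_+\sqcup\Lambda_i$;
\item the support of $B_i$ meets $\ff$ only in $\Lambda_i\sqcup K_-$.
\end{itemize}
As the Reeb translates approach $\Lambda_i$, they cross the boundary of a linking disk of $\Lambda_i$ exactly once. So $A_i$ has microstalk $\Z$ along $\Lambda_i$, up to a shift.

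The isotopy that computes $I$ also satisfies \ref{W1} for the smaller stop $K_+\sqcup K_-$. So by \ref{W3}, the microstalks of $I$ are the Floer complexes of the closed Lagrangian $L_0$ with the co-cores of $X$. These are perfect. It now follows from \eqref{eqn: triangle} that all our modules are proper.

By Proposition \ref{prop: modules}, $\PP(A_i)$ is a null-cobordism of its restriction to $\Lambda_i\sqcup K_+$. On $\Lambda_i\cong L_i$, this restriction is the constant sheaf $\Z$, with a form given by an orientation. On $K_+$, where $B_i$ vanishes, it is the Poincar\'e sheaf $\mathcal E=\PP(I)|_{K_+}$. Thus, after changing a sign, $\PP(A_i)$ is a cobordism from $\Z_{\Lambda_i}$ to $\mathcal E$. The sheaf $\mathcal E$ does not depend on $i$. We view these cobordisms on a compact domain $P\simeq X$ in $Y$ that contains $\fc$, and we claim that they are h-cobordisms.

The arc $\alpha_i$ becomes zero when the points of $\fg$ in $[0,\theta_i)$ are deleted. So $L_i\otimes\alpha_i$ becomes zero when the corresponding components of $\ff$ are deleted. By \ref{W2}, it is a summand of a twisted complex of linking disks of those components. By the Yoneda lemma, $\Hom(A_i,E)=0$ for every module $E$ that vanishes on those linking disks. In the same way, $\beta_i$ becomes zero when $\theta_0$ and $\theta_1$ are deleted. So $\Hom(B_i,E)=0$ for every module $E$ that vanishes on the linking disks of $\Lambda_0$ and $\Lambda_1$.

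These conditions depend only on the support of $E$, and $E$ need not be proper. We may therefore apply them to $B_i\otimes\cL$ and $I\otimes\cL$ respectively, where $\cL=\Z[\pi_1X]$. This gives
\[
\Hom(A_i,B_i\otimes\cL)=0,\qquad\Hom(B_i,I\otimes\cL)=0.
\]
By Proposition \ref{prop: modules}(1), the sheaves $\HH(A_i,B_i)$ and $\HH(B_i,I)$ are globally acyclic on $P$. Hence both maps
\begin{equation}\label{eqn: zigzag}
\HH(A_i,A_i)\to\HH(A_i,I)\leftarrow\HH(I,I)
\end{equation}
have globally acyclic cones. Both are isomorphisms along $K_+$.

Finally, $I$ is supported on $K\times\R$, where the imaginary part of the coordinate on $\C$ vanishes. By \ref{M2}, $\HH(I,I)$ is constant in the $\R$-direction. So the restriction $\HH(I,I)\to\mathcal E$ has a globally acyclic fiber. By \eqref{eqn: zigzag}, so does $\PP(A_i)\to\mathcal E$. This proves the claim. Composing the two h-cobordisms gives one from $\Z_{\Lambda_0}$ to $\Z_{\Lambda_1}$. Since $\Lambda_i\to P\simeq X$ is homotopic to the inclusion of $L_i$, the theorem follows.
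\end{proof}

To apply surgery theory, we must pass from symmetric to quadratic forms. The next lemma is the basis of Weiss's visible L-theory \cite{We}. We include a proof in the language of sheaves.

\begin{lemma}\label{lem: tate}
Let $A$ be a globally acyclic constructible sheaf on a finite connected complex $P$. Then the spaces of quadratic and symmetric forms on $A$ are equivalent.
\end{lemma}
\begin{proof}
We must show that the Tate construction $\Theta(A)=(\Gamma(P;A\otimes A)^\vee)^{tC_2}$ vanishes. The functor $\Theta$ is exact, because the Tate construction kills the induced cross terms. Let $\mathcal D$ be the category of sheaves constructible for a triangulation adapted to $A$. It is generated by the constant sheaves $\Z_\sigma$ on closed simplices, and $\mathcal D^{op}$ is the category of perfect modules over the face poset. We have $\Theta(\Z_\sigma)=\Z^{tC_2}$, and $\Theta$ inverts every restriction map $\Z_\sigma\to\Z_\tau$. So $\Theta$ vanishes on the thick subcategory $\mathcal D_0$ generated by the cones of these maps.

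Inverting all morphisms of the face poset gives the homotopy type of $P$. Hence $(\mathcal D/\mathcal D_0)^{op}$ embeds in the category of perfect modules over $C_*(\Omega P)$. The base change of the image of $A$ to $H_0(\Omega P)=\Z[\pi_1P]$ is dual to $\Gamma(P;A\otimes\Z[\pi_1P])$, which is zero. A perfect module over a connective algebra vanishes if its base change to $H_0$ does. Therefore $A\in\mathcal D_0$.
\end{proof}

We can now prove the uniqueness theorem.

\begin{proof}[Proof of Theorem \ref{thm: unique}]
Write $Q=L_0$. Push the h-cobordism of Theorem \ref{thm: hcob} forward along a simplicial approximation of $r$. We get an h-cobordism
\begin{equation}\label{eqn: pushed}
f_{0*}\Z\leftarrow B\to f_{1*}\Z
\end{equation}
on $Q$, where $f_0:L_0\to Q$ is homotopic to the identity and $f_1:L_1\to Q$ is homotopic to $r|_{L_1}$. Orient $Q$ so that $f_0$ has degree one.

Let $\cN$ be the category of globally acyclic sheaves on $Q$. For $A\in\cN$, we have $\Hom(\Z_Q,A)=\Gamma(Q;A)=0$ and $\Hom(A,\Z_Q)=\Gamma(Q;A)^\vee[-n]=0$. So the thick subcategory generated by $\Z_Q$ and $\cN$ is a direct product $\langle\Z_Q\rangle\times\cN$. Duality and forms respect this decomposition.

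Since $f_0$ is a homotopy equivalence, $f_{0*}\Z=\Z_Q\oplus\mathcal K_0$ with $\mathcal K_0\in\cN$. Both maps in \eqref{eqn: pushed} have fibers in $\cN$. It follows that
\[
B=\Z_Q\oplus B',\qquad f_{1*}\Z=\Z_Q\oplus\mathcal K_1,\qquad B',\mathcal K_1\in\cN,
\]
and that both maps are isomorphisms on the summands $\Z_Q$. The inclusion of $\Z_Q$ in $f_{1*}\Z$ generates $H^0(L_1;\Z)$, so up to sign it is the unit map. Comparing the forms on the summands $\Z_Q$ shows that $f_1$ has degree one.

Since $\mathcal K_1\in\cN$, the map $f_1$ is an isomorphism on homology with coefficients in $\Z[\pi_1Q]$. In particular, it is surjective on $\pi_1$. It is injective on $\pi_1$ by assumption, and so it is a homotopy equivalence by Whitehead's theorem.

The second factor of \eqref{eqn: pushed} is a cobordism $\mathcal K_0\leftarrow B'\to\mathcal K_1$ inside $\cN$. By Lemma \ref{lem: tate}, the forms on $\mathcal K_0$ and $\mathcal K_1$ have unique quadratic refinements, and $B'$ is a quadratic cobordism between them. By \ref{R2}, $f_0$ and $f_1$ define the same element of $\mathcal S(Q)$. This gives the required h-cobordism. If $Wh(\pi_1Q)=0$, it is a product by the topological s-cobordism theorem, and so $f_1$ is homotopic to a homeomorphism.
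\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: rho}]
The first statement follows from Theorem \ref{thm: hcob} and \ref{R1}. For the second, choose $k>0$ such that $k$ copies of $L_i$ bound an oriented manifold $W_i$ over $BG$. By definition, $\rho(L_i)$ is $1/k$ times the $G$-signature of the $G$-cover of $W_i$, modulo rational multiples of the regular representation.

Glue $W_0$ to $-W_1$ along $k$ copies of the algebraic h-cobordism. The result is a Poincar\'e sheaf on a finite subcomplex of $BG$, and it defines a class in $H_{n+1}(BG;\LL)$. With $\R[G]$-coefficients, the h-cobordism is a chain equivalence. So by Novikov additivity, the $G$-signature of this class is the difference of those of $W_0$ and $W_1$. Since $G$ is finite, every class in $H_{n+1}(BG;\LL)\otimes\mathbb Q$ comes from a point. Its $G$-signature is therefore a multiple of the regular representation.
\end{proof}

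It remains to prove the existence theorem.

\begin{proof}[Proof of Theorem \ref{thm: exist}]
Apply Proposition \ref{prop: modules} to $X$ with the empty stop. The core $K\simeq X$ is an $n$-dimensional Poincar\'e complex, and it carries the $n$-dimensional Poincar\'e sheaf $\PP=\PP(E)$. The identity of $E$ is a map $u:\Z_K\to\PP$. Pulling back the form along $u$ gives a form on $\Z_K$, that is, a class $c\in H_n(K;\Z)$.

We first compute $c$. Orient an $n$-simplex with microstalk $V$ so that the pairing on it is $\tr(xy)$. The coefficient of $c$ on this simplex is $\tr(\mathrm{id})=\chi(V)$. The co-cores generate $\W(X)$ and $\chi(E(T))=1$, so these coefficients have greatest common divisor one. Hence $c$ generates $H_n(K;\Z)=\Z$, and we orient $K$ so that $c=[K]$.

The composite
\[
\Gamma(K;\Z)\xrightarrow{u}\Gamma(K;\PP)\cong\Gamma(K;\PP)^\vee[-n]\xrightarrow{u^\vee}\Gamma(K;\Z)^\vee[-n]
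\]
is cap product with $[K]$, which is an equivalence. So $u$ makes $H^*(K;\Z)$ a direct summand of $H^*(K;\PP)=\Ext^*(E,E)$. These groups are finitely generated and abstractly isomorphic, so $u$ is an isomorphism on cohomology. Since $K$ is simply-connected, the cone of $u$ is globally acyclic. Therefore $\Z_K\leftarrow\Z_K\to\PP$ is a cobordism modulo globally acyclic sheaves, and $\PP$ equals $(\Z_K,[K])$ in $VL^n(K)$.

Let $z\in H_n(K;\LL\langle0\rangle)$ be the class of $\PP$, and let $z'$ be its image in $H_n(K;\mathbb N)$. By \ref{R3}, $z'$ and $\nu(K)$ have the same image in $H_n(K;\overline{\mathbb N})$. They also have the same degree. Indeed, over $\R$ the degree zero cohomology of $\End(V)$ is $\bigoplus_j\End(H^jV)$, and the pairing on the $j$th summand is $(-1)^j$ times the ordinary trace form. So the signature of the stalk is $\chi(V)$, and the degree of $z$ is $c=[K]$ by \ref{R1}.

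The fiber of $\mathbb N\to\overline{\mathbb N}$ has $\pi_0=8\Z$ and no higher homotopy groups. Since $\dim K=n$, the kernel of $H_n(K;\mathbb N)\to H_n(K;\overline{\mathbb N})$ is the image of $H_n(K;8\Z)$. The degree is injective on this group. Hence $z'=\nu(K)$, and so $\nu(K)$ lifts to $H_n(K;\LL\langle0\rangle)$. By \ref{R3}, $K$ is homotopy equivalent to a closed topological manifold.
\end{proof}

\end{document}
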